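# Partially transposed Wishart matrices at the optimal scale: rigidity, universality and the PPT critical window

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the joint law of all eigenvalues of a partially transposed Wishart matrix with that of the GOE or GUE, at an essentially optimal resolution. For a $d\times d$ system with an ancilla of dimension $p\asymp d^2$, we obtain the semicircle law with error $d^{-2+\varepsilon}$, Tracy–Widom fluctuations at both edges, and bulk universality. The PPT transition takes place in the window $p=4d^2+xd^{2/3}$, and we find its profile. We also prove Aubrun's conjecture that a Hilbert–Schmidt random state is PPT with probability at most $e^{-cd^4}$.

## 1. Introduction

Let $\mathbb K=\mathbb R$ ($\beta=1$) or $\mathbb K=\mathbb C$ ($\beta=2$). Let $d_1\le d_2$ and $N=d_1d_2$, and let $X$ be an $N\times p$ matrix of independent standard Gaussians in $\mathbb K$. Write $\Gamma=\mathrm{id}\otimes T$ for partial transposition of operators on $\mathbb K^{d_1}\otimes\mathbb K^{d_2}$, and put
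$$W=\frac1pXX^*,\qquad H=\sqrt{p/N}\,(W^\Gamma-I).$$
The random induced state $W/\operatorname{Tr}W$ is called *PPT* if $W^\Gamma\ge0$.

Let $V$ be an independent $N\times N$ GOE or GUE matrix with off-diagonal variance $1/N$. Write $\lambda(A)=(\lambda_1\ge\dots\ge\lambda_N)$ for the spectrum of $A$, and $\mu_{sc}$ for the semicircle law on $[-2,2]$.

### Previous results

For $d_1=d_2=d$ and $p=\lfloor\alpha d^2\rfloor$, Aubrun [1] proved that the empirical eigenvalue distribution of $H$ tends to $\mu_{sc}$ and that its extreme eigenvalues tend to $\pm2$. He deduced that $\alpha=4$ is the PPT threshold, with $\mathbb P(W^\Gamma\ge0)\le Ce^{-cd^2}$ for $\alpha<4$. For $\alpha=1$ he conjectured the bound $e^{-cd^4}$, which matches the lower bound $e^{-Cd^4}$ of Aubrun and Szarek [2].

Fukuda and Śniady [9] extended the semicircle law to arbitrary $d_1\to\infty$, and the convergence of the extreme eigenvalues to $\log d_2=o(d_1^{1/6})$. Banica and Nechita [3] treated fixed $d_1$. See [12, 15] for further results on moments. General comparison inequalities for sums of independent matrices [5, 17] give polynomial error bounds after truncation. For $p\asymp N$ those errors are at least of order $N^{-1/2}$, well above the edge scale $N^{-2/3}$.

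Bhosale, Tomsovic and Lakshminarayan [4] predicted, from a GUE model and numerics, that the Tracy–Widom law governs $\lambda_N(W^\Gamma)$ and the fraction of PPT states at the threshold; see also the recent review [11]. To my knowledge, neither this prediction nor Aubrun's conjecture has been proved before.

### New results

Set
$$\nu=\sqrt{\frac{d_2}{d_1p}},\qquad \delta=\frac1N+\frac{\nu}{d_1}+\nu^2 .$$
If $p\asymp N$, then $\delta\asymp d_1^{-2}$. The *balanced regime* is $d_2=O(d_1)$ and $N=O(p)$. It contains the setting of [1], and in it $\delta\asymp1/N$.

A *box* is a set $\mathcal B=\prod_{j=1}^N[E_j^-,E_j^+]$, with infinite endpoints allowed. Write $\mathcal B^{r}=\prod_j[E_j^--r,E_j^++r]$. An event holds *with overwhelming probability* (w.o.p.) if, for every $D$, it has probability at least $1-N^{-D}$ for large $N$.

**Theorem 1 (comparison of the whole spectrum).** *Fix $\varepsilon,D>0$. Suppose $\delta\le N^{-\varepsilon}$ and $N\ge N_0(\varepsilon,D)$. For every box $\mathcal B$,*
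$$\mathbb P(\lambda(H)\in\mathcal B)\le\mathbb P\big(\lambda(V)\in\mathcal B^{N^\varepsilon\delta}\big)+N^{-D},$$
*and the same holds with $H$ and $V$ exchanged. Moreover, w.o.p. every unit eigenvector $u$ of $H$ satisfies $\|\operatorname{Tr}_2uu^*\|\le N^\varepsilon\delta d_2$.*

In the balanced regime, the resolution is the bulk eigenvalue spacing up to a factor $N^\varepsilon$, and all eigenvectors are almost maximally entangled.

**Corollary 2 (rigidity).** *Define $\gamma_j\in[-2,2]$ by $\mu_{sc}([\gamma_j,2])=j/N$. If $\delta\le N^{-\varepsilon}$, then w.o.p., for all $j$ and all intervals $I$,*
$$|\lambda_j(H)-\gamma_j|\le N^\varepsilon\Big(N^{-2/3}\min(j,N+1-j)^{-1/3}+\delta\Big),$$
$$\Big|\tfrac1N\#\{j:\lambda_j(H)\in I\}-\mu_{sc}(I)\Big|\le N^\varepsilon\delta .$$

The order $\delta$ cannot be improved in general. The term $1/N$ is the mass of one eigenvalue, and in the complex case Wick's formula gives $\frac1N\mathbb E\operatorname{Tr}H^3\ge\nu/d_1$ and $\frac1N\mathbb E\operatorname{Tr}H^4\ge2+\nu^2$.

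**Corollary 3 (Tracy–Widom law and critical window).** *Let $\mathrm{TW}_\beta$ be the Tracy–Widom distribution function. For fixed $x_0\in\mathbb R$, $\varepsilon>0$ and large $N$,*
$$\sup_{x\ge x_0}\Big|\mathbb P\big(N^{2/3}(\lambda_1(H)-2)\le x\big)-\mathrm{TW}_\beta(x)\Big|\le N^{2/3+\varepsilon}\delta,$$
*and the same holds with $-\lambda_N(H)$ in place of $\lambda_1(H)$. If $p=\lfloor4N+xN^{1/3}\rfloor$ with $x$ fixed, then*
$$\mathbb P(W^\Gamma\ge0)=\mathrm{TW}_\beta(x/4)+O\big(N^{2/3+\varepsilon}d_1^{-2}\big).$$

The last error can be made $o(1)$ whenever $d_2\le d_1^{2-c}$. It is $O(d^{-2/3+2\varepsilon})$ when $d_1=d_2=d$. In particular, at $p=4d^2$ a complex induced state is PPT with limiting probability $\mathrm{TW}_2(0)\approx0.969$.

**Theorem 4 (bulk universality).** *Fix $E_0\in(-2,2)$ and put $S_h(A)=\sum_jh(N(\lambda_j(A)-E_0))$. In the balanced regime, for all $h_1,\dots,h_m\in C_c^\infty(\mathbb R)$,*
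$$\mathbb E\prod_{l=1}^mS_{h_l}(H)-\mathbb E\prod_{l=1}^mS_{h_l}(V)\longrightarrow0 .$$
*Thus the local correlation functions of $H$ at $E_0$ have the GOE or GUE limits.*

**Theorem 5 (Aubrun's conjecture).** *Let $d_1=d_2=d$ and $p=\lfloor\alpha d^2\rfloor$, with $0<\alpha<4$. There is $c(\alpha)>0$ such that $\mathbb P(W^\Gamma\ge0)\le e^{-c(\alpha)d^4}$ for all large $d$, and for all $d\ge2$ if $\alpha=1$.*

Together with [2], this shows that PPT states occupy a fraction $e^{-\Theta(d^4)}$ of the Hilbert–Schmidt volume of all states.

### Method

We interpolate between $H$ and $V$ and expand in cumulants, as in [5, 14]. The key estimate, Lemma 8, bounds every term using only partial traces of the resolvent. It rests on a pairing inequality in the style of Buchholz [6].

We propagate the bound on these partial traces along the interpolation, in the spirit of the self-consistent comparison of Knowles and Yin [10]. The box is encoded by a sum of exponentials, as in [7]. We let its walls move outwards with time, and the resulting gain absorbs the cumulant terms pointwise. Theorem 5 has a separate short proof.

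Constants $C,c$ may depend on fixed parameters, but never on $d_1,d_2,p$ or the box. We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert–Schmidt norms. Inner products are linear in the second variable.

## 2. An exact interpolation formula

Put $\theta=(Np)^{-1/2}$ and $Z=\theta(XX^*-pI)$, so that $H=Z^\Gamma$ and $\nu=\theta d_2$. The quantity $|Z|_1=\sum_{a,b}|Z_{ab}|$ satisfies $\mathbb E|Z|_1\le2N^{3/2}$. Define
$$H_s=\sqrt s\,H+\sqrt{1-s}\,V,\qquad0\le s\le1 .$$

For a smooth function $f$ of a self-adjoint matrix, let $\nabla^kf$ be its $k$-th derivative, extended complex-multilinearly. With $e_{ab}$ the matrix units, put $J_{ab}=e_{ba}^\Gamma$ if $\beta=2$, and $J_{ab}=(e_{ab}+e_{ba})^\Gamma$ if $\beta=1$. To a $k$-linear form $\mathcal M$ associate the $N\times N$ matrix
$$\mathcal C(\mathcal M)_{ab}=\sum_{c_1,\dots,c_{k-1}}\mathcal M[J_{ac_1},J_{c_1c_2},\dots,J_{c_{k-1}b}].$$

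**Lemma 6.** *Let $K\ge4$, and let $f$ and all its derivatives be bounded. For $0<s<1$ we have $\frac d{ds}\mathbb Ef(H_s)=\mathbb E\,\mathcal E_sf$, where*
$$\mathcal E_sf=\frac\beta4\left[\frac1N\sum_{k=3}^K(\theta\sqrt s)^{k-2}\operatorname{Tr}\mathcal C(\nabla^kf)+\theta^{K-1}s^{K/2-1}\operatorname{Tr}\big(Z\,\mathcal C(\nabla^Kf)\big)\right]$$
*and all derivatives are evaluated at $H_s$.*

*Proof.* Write $\partial_{ab}g=\nabla g[J_{ab}]$. Gaussian integration by parts in the variables $X_{a\mu}$ gives, for $g=g(H_s)$,
$$\mathbb E[(XX^*-pI)_{ab}\,g]=\theta\sqrt s\sum_c\mathbb E[(XX^*)_{cb}\,\partial_{ac}g].$$
Since $p\theta^2=1/N$, this reads
$$\mathbb E[Z_{ab}g]=\frac{\sqrt s}N\mathbb E\,\partial_{ab}g+\theta\sqrt s\sum_c\mathbb E[Z_{cb}\,\partial_{ac}g].$$
Take $g=\mathcal C(\nabla^kf)_{ba}$ and sum over $a,b$. The numbers $I_k=\mathbb E\operatorname{Tr}(Z\,\mathcal C(\nabla^kf))$ then satisfy
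$$I_k=\frac{\sqrt s}N\,\mathbb E\operatorname{Tr}\mathcal C(\nabla^{k+1}f)+\theta\sqrt s\,I_{k+1}.$$

The map $\Gamma$ is a Hilbert–Schmidt isometry of the self-adjoint matrices, so $V^\Gamma$ has the law of $V$. Integrating by parts in $V^\Gamma$ gives
$$\frac d{ds}\mathbb Ef(H_s)=\frac\beta4\Big[\frac{I_1}{\sqrt s}-\frac1N\mathbb E\operatorname{Tr}\mathcal C(\nabla^2f)\Big].$$
Now iterate the recursion for $I_k$. The second-order terms cancel. ∎

## 3. A contraction inequality

Identify $v\in\mathbb K^{d_1}\otimes\mathbb K^{d_2}$ with its $d_1\times d_2$ coefficient matrix $\hat v$. Fix a self-adjoint matrix $A$, with eigenvalues $\lambda_i$ and an orthonormal eigenbasis $(u_i)$ in $\mathbb K^N$. Put $U_i=\hat u_i$. The two partial traces are
$$\operatorname{Tr}_2(u_iu_j^*)=U_iU_j^*,\qquad\operatorname{Tr}_1(u_iu_j^*)=U_i^T\overline{U_j}.\tag{1}$$

For a weight $w:\{1,\dots,N\}\to\mathbb C$, define
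$$[w]=\max\Big(\Big\|\sum_i|w(i)|U_iU_i^*\Big\|,\ \Big\|\sum_i|w(i)|U_i^*U_i\Big\|\Big).$$
This quantity is subadditive and monotone in $|w|$, and $[1]=d_2$.

A *word* in the summation indices $i_1,\dots,i_m$ is a product of matrices of compatible sizes, called its *letters*. Each letter is either a constant matrix, or one of $U_{i_l},U_{i_l}^*,U_{i_l}^T,\overline{U_{i_l}}$, possibly tensored with identity matrices.

**Lemma 7.** *If each index occurs in exactly two letters of a word $\mathcal W$, then*
$$\Big\|\sum_{i_1,\dots,i_m}w_1(i_1)\cdots w_m(i_m)\,\mathcal W\Big\|\le\prod_l[w_l]\prod_{\text{constant letters }B}\|B\| .$$

*Proof.* Split each $w_l$ into two factors of modulus $|w_l|^{1/2}$, and absorb them into the two letters carrying $i_l$. Introduce an auxiliary space $\mathbb C^N$ for each index. Replace its right-hand letter $Y(i)$ by the column $\sum_iY(i)\otimes e_i$, and its left-hand letter $Y'(i)$ by the row $\sum_iY'(i)\otimes e_i^*$. Tensor all factors between these two with the identity of the auxiliary space.

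The product of the resulting operators is exactly the sum to be bounded. The squared norms of the column and the row are $\|\sum_i Y(i)^*Y(i)\|$ and $\|\sum_i Y'(i)Y'(i)^*\|$. Both are at most $[w_l]$. ∎

A *monomial* is a $k$-linear form
$$\mathcal M[B_1,\dots,B_k]=\sum_{i_1,\dots,i_m}w_1(i_1)\cdots w_m(i_m)\;\mathcal W\prod_{j=1}^k\langle v_j',B_jv_j\rangle .\tag{2}$$
Here $\mathcal W$ is a $1\times1$ word, and each of the $2k$ *slots* $v_j,v_j'$ is one of $u_{i_1},\dots,u_{i_m}$. Each index must occur exactly twice among the slots and letters. The *size* of (2) is $\prod_l[w_l]$ times the product of the norms of the constant letters.

A *marked monomial* is defined in the same way, with three changes.

- There is an additional sum over $a,b\in\{1,\dots,N\}$. One slot is $u_a$ and another slot is $u_b$.
- There is an additional factor $\langle x_a,\mathcal W'y_b\rangle$. Here $(x_a),(y_b)$ are arbitrary families of vectors and $\mathcal W'$ is a word in $i_1,\dots,i_m$. Each $i_l$ still occurs exactly twice in total.
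- The size is multiplied by $(\sum_a\|x_a\|^2)^{1/2}(\sum_b\|y_b\|^2)^{1/2}$.

Let $\|\mathcal M\|_0$ be the infimum of the total size over all decompositions of $\mathcal M$ as a sum of monomials. Define $\|\mathcal M\|_\bullet$ in the same way with marked monomials. These are seminorms on finite-dimensional spaces, so the triangle inequality extends to convergent series and integrals. They are invariant under permutations of the arguments. For products of forms in disjoint sets of arguments,
$$\|\mathcal M\mathcal M'\|_0\le\|\mathcal M\|_0\|\mathcal M'\|_0,\qquad\|\mathcal M\mathcal M'\|_\bullet\le\|\mathcal M\|_\bullet\|\mathcal M'\|_0.\tag{3}$$

**Lemma 8.** *For a $k$-linear form $\mathcal M$, every entry of $\mathcal C(\mathcal M)$ has modulus at most $2^k\|\mathcal M\|_0$. Moreover,*
$$|\operatorname{Tr}\mathcal C(\mathcal M)|\le2^k\|\mathcal M\|_\bullet\times\begin{cases}1,&k\text{ odd},\\ d_1,&k\text{ even}.\end{cases}$$

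*Proof.* If $\beta=2$, then $\langle v',J_{ab}v\rangle=((vv'^*)^\Gamma)_{ab}$. So $\mathcal C$ replaces the product of brackets in (2) by
$$\Pi=(v_1v_1'^*)^\Gamma\cdots(v_kv_k'^*)^\Gamma .$$
If $\beta=1$, we get a sum of $2^k$ such products, in which some pairs $v_j,v_j'$ are exchanged. It suffices to treat one product.

The operator $(vv'^*)^\Gamma$ acts on $d_1\times d_2$ matrices by $Y\mapsto\hat v\,Y^T\,\overline{\hat v'}$. Define the alternating words of length $k$
$$P_1=\hat v_1\hat v_2'^*\hat v_3\cdots,\qquad P_2=\hat v_1'^*\hat v_2\hat v_3'^*\cdots .$$
By induction, $\Pi$ acts by $Y\mapsto P_1YP_2^T$ for even $k$, and by $Y\mapsto P_1Y^TP_2^T$ for odd $k$. Each entry of $\Pi$ is therefore an entry of $P_1$ times an entry of $P_2$. This is a $1\times1$ word whose constant letters are unit vectors, so Lemma 7 gives the first claim.

For the second claim, we have
$$\operatorname{Tr}\Pi=\operatorname{Tr}(P_1P_2)\quad(k\text{ odd}),\qquad\operatorname{Tr}\Pi=\operatorname{Tr}P_1\operatorname{Tr}P_2\quad(k\text{ even}).$$
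Consider a marked monomial. Let $Y_a\in\{U_a,U_a^*\}$ and $Y_b'\in\{U_b,U_b^*\}$ be the factors coming from its two marked slots. We write $\operatorname{Tr}\Pi=\langle Y_a^*,\mathcal TY_b'\rangle_{HS}$, with an operator $\mathcal T$ independent of $a,b$. Below, $S,S',S''$ are words in the other slots.

1. If $k$ is odd, then $\operatorname{Tr}\Pi=\operatorname{Tr}(Y_aSY_b'S')$. Take $\mathcal TY=SYS'$.
2. If $k$ is even and both marked factors lie in the same trace, there is an extra scalar factor $\operatorname{Tr}S''$. After a cyclic rotation $S''$ is $d_1\times d_1$, so this factor is a sum of $d_1$ words $e_c^*S''e_c$.
3. Otherwise $\operatorname{Tr}\Pi=\operatorname{Tr}(Y_aS)\operatorname{Tr}(Y_b'S')$. Take $\mathcal TY=\operatorname{Tr}(YS')\,S$. This map first multiplies $Y$ by $S'$, on the side that yields a $d_1\times d_1$ matrix. It then applies $B\mapsto(\operatorname{Tr}B)I_{d_1}$, which has norm $d_1$ on Hilbert–Schmidt space. Finally it multiplies by $S$ on the appropriate side.

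On Hilbert–Schmidt space, left and right multiplication by $B$ are $B\otimes I$ and $I\otimes B^T$. So $\mathcal T$ is a word in case 1, a sum of $d_1$ words in case 2, and a word with one constant letter of norm $d_1$ in case 3.

The sum over $a,b$ equals $\langle\xi,(\mathcal T\otimes\mathcal W'\otimes\mathcal W)\xi'\rangle$, where
$$\xi=\sum_aY_a^*\otimes x_a,\qquad\xi'=\sum_bY_b'\otimes y_b .$$
Orthonormality of $(u_i)$ gives $\|\xi\|^2=\sum_a\|x_a\|^2$ and $\|\xi'\|^2=\sum_b\|y_b\|^2$. A tensor product of words is a word, so Lemma 7 bounds the sum over the remaining indices as claimed. ∎

**Lemma 9.** *Suppose that at $A=H_s$, for some $L\ge1$ and all $1\le k\le K$,*
$$\|\nabla^kf\|_0\le\omega_0(d_2L)^k,\qquad\|\nabla^kf\|_\bullet\le\omega_\bullet(d_2L)^{k-1}.$$
*Then*
$$|\mathcal E_sf|\le C_K\Big(\delta L^3(1+\nu L)^K\omega_\bullet+NL(\nu L)^{K-1}|Z|_1\,\omega_0\Big).$$

*Proof.* Apply Lemma 8 to each term of $\mathcal E_sf$. For $k=3$ use $\theta d_2^2/N=\nu/d_1$. For $k\ge4$ use $\theta^{k-2}d_1d_2^{k-1}/N=\nu^2\nu^{k-4}$. For the remainder use $\theta^{K-1}d_2^K\le N\nu^{K-1}$. ∎

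## 4. Two families of observables

Fix $0<\eta\le1$. For $E\in\mathbb R$ let $G=(A-E-\mathrm i\eta)^{-1}$, with eigenvalues $g_i=g_i(E)$. Put
$$\Lambda=\max\Big(1,\ \sup_{E\in\mathbb R}\frac{[g(E)]}{d_2}\Big),\qquad M=M(A)=\max\Big(1,\ \sup_{E\in\eta\mathbb Z}\frac{[\operatorname{Im}g(E)]}{d_2}\Big).$$
For a grid cell $I=[E',E'+\eta)$ with $E'\in\eta\mathbb Z$, we have $\mathbf 1_{\lambda_i\in I}\le2\eta\operatorname{Im}g_i(E')$. Hence
$$[\mathbf 1_{\lambda_i\in I}]\le2\eta d_2M.\tag{4}$$
On a cell $m$ steps away from $E$ we have $|g_i(E)|\le C/(\eta(1+m))$. At most $N$ cells contain an eigenvalue, so
$$\Lambda\le CM\log N,\qquad\text{and trivially}\qquad\Lambda\le1/\eta.\tag{5}$$

### Smoothed counting functions

Fix an integer $n\ge2$. Let $\phi(y)=c_n\int_{-\infty}^y(1+x^2)^{-n}dx$, normalised by $\phi(\infty)=1$. Define
$$\mathcal N_E(A)=\operatorname{Tr}\phi\Big(\frac{A-E}\eta\Big),\qquad\varrho_E=-\partial_E\mathcal N_E=c_n\eta^{2n-1}\sum_i|g_i|^{2n}.$$

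**Lemma 10.** *For each fixed $r\ge1$,*
$$\|\nabla^r\mathcal N_E\|_0\le C(d_2\Lambda)^r,\qquad\|\nabla^r\mathcal N_E\|_\bullet\le C\varrho_E(d_2\Lambda)^{r-1}.$$

*Proof.* We have $\nabla\mathcal N_E[B]=c_n\eta^{2n-1}\operatorname{Tr}(G^nG^{*n}B)$ and $\nabla G[B]=-GBG$. Up to constant factors and permutations of the arguments, $\nabla^r\mathcal N_E$ is therefore a sum of $O(1)$ forms
$$\eta^{2n-1}\sum_{i_1,\dots,i_r}\prod_{l=1}^rw_l(i_l)\langle u_{i_l},B_lu_{i_{l+1}}\rangle,\qquad i_{r+1}=i_1.$$
Here $|w_l|=|g|^{m_l}$, with $m_l\ge1$ and $\sum_l(m_l-1)=2n-1$. Since $\eta^{m_l-1}|w_l|\le|g|$, this is a monomial of size at most $(d_2\Lambda)^r$.

For the second bound, split the sum according to the first position $l$ at which $|g_{i_l}|$ is largest, and according to the value $i=i_l$. For fixed $l$ and $i$, the constraints on the other indices are separate: $|g_{i_{l'}}|<|g_i|$ if $l'<l$, and $|g_{i_{l'}}|\le|g_i|$ if $l'>l$. Absorb these constraints into the weights, which then satisfy $|w_{l'}|\le|g_i|^{m_{l'}-1}|g|$.

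Mark the two slots occupied by $u_i$, using the scalars $x_a=\mathbf 1_{a=i}$ and $y_b=\mathbf 1_{b=i}$. This gives a marked monomial of size at most $\eta^{2n-1}|g_i|^{2n}(d_2\Lambda)^{r-1}$. Sum over $i$ and $l$. ∎

### A potential controlling the partial traces

Assume now that $\eta\ge1/N$. For $\sigma=1,2$, let $R_\sigma(E)=d_2^{-1}\operatorname{Tr}_\sigma\operatorname{Im}G\ge0$. By (1), $\max_\sigma\|R_\sigma(E)\|=[\operatorname{Im}g(E)]/d_2$. For an integer $q\ge2$, put
$$\Phi(A)=N^2+\sum_{E\in\eta\mathbb Z}\ \sum_{\sigma=1}^2\operatorname{Tr}R_\sigma(E)^q .$$
For fixed $N$, each derivative of a summand is bounded by a constant times $\sum_i|g_i(E)|^2$. So $\Phi$ is smooth, and it and all its derivatives are bounded. Also $\sum_{E,\sigma}\operatorname{Tr}R_\sigma(E)\le CN/\eta\le CN^2$. It follows that
$$M^q\le\Phi\le CN^2M^q,\qquad\sum_{E,\sigma}\operatorname{Tr}R_\sigma(E)^j\le C\Phi\quad(1\le j\le q).\tag{6}$$

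**Lemma 11.** *For $1\le r<q$,*
$$\|\nabla^r\Phi\|_0\le C\Phi\,(d_2\Lambda^2)^r,\qquad\|\nabla^r\Phi\|_\bullet\le C\eta^{-1}\Phi\,(d_2\Lambda^2)^{r-1}.$$

*Proof.* Fix $E,\sigma$ and write $R=R_\sigma(E)$. Let $\widetilde U_i=U_i$ if $\sigma=2$, and $\widetilde U_i=U_i^T$ if $\sigma=1$. Up to constant factors, $\nabla^r\operatorname{Tr}R^q$ is a sum of $O(1)$ forms
$$d_2^{-m}\operatorname{Tr}(R^{q_1}T_1\cdots R^{q_m}T_m),\qquad1\le m\le r,\quad\sum_lq_l=q-m.$$
The $r$ arguments are distributed among $T_1,\dots,T_m$. A factor $T_l$ that receives the arguments $B_1,\dots,B_j$, where $j\ge1$, has the form
$$\operatorname{Tr}_\sigma(GB_1G\cdots B_jG)=\sum_{i_0,\dots,i_j}g_{i_0}\cdots g_{i_j}\,\langle u_{i_0},B_1u_{i_1}\rangle\cdots\langle u_{i_{j-1}},B_ju_{i_j}\rangle\,\widetilde U_{i_0}\widetilde U_{i_j}^*,$$
or the same with $G^*,\bar g$ in place of $G,g$. There are $r+m$ indices in all, and each occurs exactly twice.

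Expand each $R^{q_l}$, including those with $q_l=0$, in an orthonormal eigenbasis of $R$. Split the sum according to the first position carrying the largest of the $m$ eigenvalues, and according to the eigenpair $(\rho,x)$ at that position. After cyclic relabelling, each piece is
$$d_2^{-m}\rho^{q_1}\langle x,\,T_1R'_2T_2\cdots R'_mT_m\,x\rangle,\qquad\|R'_l\|\le\rho^{q_l},\tag{7}$$
where $R'_l$ is a spectral truncation of $R^{q_l}$. This is a monomial of size at most
$$d_2^{-m}\rho^{q-m}(d_2\Lambda)^{r+m}\le\rho^{q-m}(d_2\Lambda^2)^r .$$

It is also a marked monomial. Let $a$ be the first index of $T_1$ and $b$ the last index of $T_m$. Up to phases, take $x_a=|g_a|\widetilde U_a^*x$ and $y_b=|g_b|\widetilde U_b^*x$. Since $|g_a|^2=\eta^{-1}\operatorname{Im}g_a$,
$$\sum_a\|x_a\|^2=\sum_b\|y_b\|^2=\frac{d_2}\eta\langle x,Rx\rangle=\frac{d_2\rho}\eta .$$
So the marked size of (7) is at most
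$$d_2^{-m}\rho^{q-m}\,\frac{d_2\rho}{\eta}\,(d_2\Lambda)^{r+m-2}\le\eta^{-1}\rho^{q-m+1}(d_2\Lambda^2)^{r-1}.$$
Sum over the eigenpairs of $R$ and over $E,\sigma$, using (6). ∎

## 5. Proof of Theorem 1 and its corollaries

Assume $\delta\le N^{-\varepsilon}$, which forces $\varepsilon\le1$. Set $\eta=N^\varepsilon\delta\in[1/N,1]$ and $\ell=N^\varepsilon\eta$. Note that $\nu\le N^{-\varepsilon/2}$.

**Proposition 12.** *Fix $D>0$ and $0<\kappa\le\varepsilon/40$. For large $N$, all $s_0,s_1\in[0,1]$ and all boxes $\mathcal B$,*
$$\mathbb P\big(\lambda(H_{s_0})\in\mathcal B,\ M(H_{s_0})\le N^\kappa\big)\le\mathbb P\big(\lambda(H_{s_1})\in\mathcal B^{3\ell},\ M(H_{s_1})\le N^{4\kappa}\big)+3N^{-D}.$$

*Proof.* Choose integers $n,K,q$, in this order, such that
$$(2n-1)\varepsilon>1,\qquad(K-1)\varepsilon/4\ge D+5,\qquad\kappa q\ge3K+D+20 .$$
By the choice of $n$, we have $|\phi(y)-\mathbf 1_{y>0}|\le1/(4N)$ for $|y|\ge N^\varepsilon$. Hence
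$$\#\{i:\lambda_i\ge E+\ell\}-\tfrac14\le\mathcal N_E\le\#\{i:\lambda_i>E-\ell\}+\tfrac14.\tag{8}$$

*Step 1: the test function.* Let $\tau=(\log N)^2$. For $t\in[0,1]$, put $E_j^\pm(t)=E_j^\pm\pm(\ell+t\eta)$ and
$$Y_j^\pm=\exp\Big(\pm\tau\big(\mathcal N_{E_j^\pm(t)}-j+\tfrac12\big)\Big),$$
$$Q_t=e^{-t}N^{-2\kappa q}\,\Phi+\sum_{j,\pm}Y_j^\pm,\qquad f_t=\frac1{1+Q_t}.$$
Terms with an infinite endpoint are omitted. Every summand of $Q_t$ decreases in $t$, and
$$-\partial_tY_j^\pm=\tau\eta\,\varrho_{E_j^\pm(t)}\,Y_j^\pm.\tag{9}$$
In particular, $\partial_tf_t=f_t^2|\partial_tQ_t|\ge0$.

Let $L=\tau\Lambda^2$. The chain rule, (3), (9) and Lemmas 10 and 11 give, for $1\le r\le K$,
$$\|\nabla^rQ_t\|_0\le CQ_t(d_2L)^r,\qquad\|\nabla^rQ_t\|_\bullet\le C\eta^{-1}|\partial_tQ_t|(d_2L)^{r-1}.$$
Up to constant factors, $\nabla^kf_t$ is a sum of $O(1)$ products $f_t^{m+1}\,\nabla^{r_1}Q_t\cdots\nabla^{r_m}Q_t$ with $\sum_l r_l=k$. Using (3) and $f_tQ_t\le1$, we obtain, for $1\le k\le K$,
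$$\|\nabla^kf_t\|_0\le Cf_t(d_2L)^k,\qquad\|\nabla^kf_t\|_\bullet\le C\eta^{-1}(\partial_tf_t)(d_2L)^{k-1}.\tag{10}$$

*Step 2: a pointwise inequality.* We claim that, for all $s,t$ and all outcomes,
$$|\mathcal E_sf_t|\le(\partial_tf_t)(H_s)+N^{-D-2}(1+|Z|_1).\tag{11}$$

Suppose first that $M(H_s)\le N^{\varepsilon/10}$. By (5), $L\le N^{\varepsilon/4}$, and so $\nu L\le N^{-\varepsilon/4}$. Lemma 9, (10) and $\delta/\eta=N^{-\varepsilon}$ give
$$|\mathcal E_sf_t|\le CN^{-\varepsilon/4}\,\partial_tf_t+CN^{2-(K-1)\varepsilon/4}|Z|_1 .$$
This implies (11) by the choice of $K$.

Suppose instead that $M(H_s)>N^{\varepsilon/10}\ge N^{4\kappa}$. Then $f_t\le eN^{-2\kappa q}$ by (6). We always have $L\le N^3$ and $\eta\varrho_E\le CN$, and hence $\eta^{-1}\partial_tf_t\le N^3f_t$. Lemma 9 now gives
$$|\mathcal E_sf_t|\le CN^{3K+12}(1+|Z|_1)f_t .$$
This implies (11) by the choice of $q$.

*Step 3: integration.* Let $s(t)=s_0+t(s_1-s_0)$, so that $|s'|\le1$. By Lemma 6 and (11),
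$$\frac d{dt}\mathbb Ef_t(H_{s(t)})\ge-N^{-D-2}(1+\mathbb E|Z|_1)\ge-N^{-D}.$$
Therefore $\mathbb Ef_0(H_{s_0})\le\mathbb Ef_1(H_{s_1})+N^{-D}$.

If $\lambda(A)\in\mathcal B$, then (8) shows that every $Y_j^\pm$ is at most $e^{-\tau/4}$ at $t=0$. If also $M(A)\le N^\kappa$, then (6) gives $f_0(A)\ge1-N^{-D}$.

If $\lambda(A)\notin\mathcal B^{3\ell}$, then (8) shows that some $Y_j^\pm$ is at least $e^{\tau/4}$ at $t=1$. If $M(A)>N^{4\kappa}$, then $Q_1\ge e^{-1}N^{2\kappa q}$. In either case $f_1(A)\le N^{-D}$. The proposition follows. ∎

We now use two known facts about $V$. Both hold for every fixed $\varepsilon>0$.

* **(R)** [8, Theorem 2.2] W.o.p., $|\lambda_j(V)-\gamma_j|\le N^{\varepsilon-2/3}\min(j,N+1-j)^{-1/3}$ for all $j$, and every interval $I$ contains $N\mu_{sc}(I)+O(N^\varepsilon)$ eigenvalues of $V$.
* **(T)** [16, Theorem 1.3] For fixed $x_0$ and large $N$, $\sup_{x\ge x_0}|\mathbb P(N^{2/3}(\lambda_1(V)-2)\le x)-\mathrm{TW}_\beta(x)|\le N^{-1/3+\varepsilon}$.

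**Proof of Theorem 1.** Up to a phase, each eigenvector of $V$ is a normalised Gaussian vector. With probability at least $1-Ce^{-cd_2}$, a $d_1\times d_2$ standard Gaussian matrix has operator norm at most $C\sqrt{d_2}$ and squared Hilbert–Schmidt norm at least $N/2$. Since $d_2\ge\sqrt N$, w.o.p. all eigenvectors of $V$ satisfy $\|U_i\|^2\le Cd_2/N$. On this event, $[\operatorname{Im}g]/d_2\le CN^{-1}\sum_i\operatorname{Im}g_i$. By (R) and $\eta\ge1/N$, it follows that $M(V)\le N^\kappa$ w.o.p., for every $\kappa>0$.

Apply Proposition 12 with $s_0=0$ and $\mathcal B=\mathbb R^N$. Since $\kappa$ is arbitrary, we get $M(H_s)\le N^\kappa$ w.o.p. for every $\kappa>0$, with probability bounds uniform in $s$. We may therefore drop the conditions on $M$ from Proposition 12, at the cost of another $N^{-D}$.

Taking $(s_0,s_1)=(0,s)$ and $(s,0)$ gives both box inequalities, with enlargement $3N^{2\varepsilon}\delta$. By (4), w.o.p. every unit eigenvector satisfies $\|\hat u\|^2\le2\eta d_2M\le N^{2\varepsilon}\delta d_2$. Running the argument with $\varepsilon/3$ and $D+1$ completes the proof. ∎

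The proof shows that Theorem 1 holds for every $H_s$, uniformly in $s\in[0,1]$.

**Proof of Corollary 2.** Apply Theorem 1 to the box given by (R), with $\varepsilon/2$ in place of $\varepsilon$ in both. This gives the first estimate. On the same event, the $\mu_{sc}$-measure of the interval between $\lambda_j(H)$ and $\gamma_j$ is at most $C(N^{3\varepsilon/4-1}+N^{\varepsilon/2}\delta)$ for every $j$. This gives the second estimate. ∎

**Proof of Corollary 3.** The first claim is trivial unless $\delta\le N^{-2/3-\varepsilon}$. In that case apply Theorem 1, with $\varepsilon/2$, to boxes that constrain only $\lambda_1$ or only $\lambda_N$. Conclude using (T), the symmetry of $V$ under $V\mapsto-V$, the boundedness of $\mathrm{TW}_\beta'$, and $N^{2/3}\delta\ge N^{-1/3}$.

For the second claim, $W^\Gamma\ge0$ if and only if $-\lambda_N(H)\le\sqrt{p/N}$, and
$$\sqrt{p/N}=2+\tfrac x4N^{-2/3}+O(N^{-1}).\qquad∎$$

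## 6. Proof of Theorem 4

We follow the three-step strategy of Erdős, Schlein, Yau and Yin, described in [13]. Let $t_0=N^{-1/2}$ and $F=\prod_lS_{h_l}$. We compare $H$ with $H_{1-t_0}$, and then $H_{1-t_0}$ with $V$.

**From $H$ to $H_{1-t_0}$.** Put $\zeta=1/100$ and $\varepsilon=\zeta/(2m)$. We use $\mathcal N_E$ with $n=2$ and $\eta=N^{-1-\zeta}$, which Lemma 10 allows. Define
$$\widetilde S_h=\int h'(x)\,\mathcal N_{E_0+x/N}\,dx,\qquad f=\prod_l\widetilde S_{h_l}.$$
Then $\widetilde S_h=S_{\tilde h}$, where $\tilde h$ is the convolution of $h$ with $N^\zeta\phi'(N^\zeta\,\cdot)$. In particular, $|\tilde h(x)-h(x)|\le CN^{-\zeta}(1+x^2)^{-1}$.

Theorem 1 and Corollary 2 hold for each $H_s$, and here $\delta=O(1/N)$. So w.o.p. every interval of length $1/N$ contains at most $N^\varepsilon$ eigenvalues of $H_s$, and $\max_i\|U_i\|^2\le N^{\varepsilon-1}d_2$. On this event, for all $E$,
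$$\varrho_E\le C\sum_i|g_i(E)|\le CN^{1+\zeta+\varepsilon},\qquad\Lambda\le CN^{2\zeta},$$
$$|S_{h_l}|+|\widetilde S_{h_l}|\le CN^\varepsilon,\qquad|F-f|\le CN^{m\varepsilon-\zeta}=CN^{-\zeta/2}.$$

By Lemma 10 and (3), the hypotheses of Lemma 9 hold on this event with $L=CN^{2\zeta}$, $\omega_0=CN^\zeta$ and $\omega_\bullet=CN^{1+2\zeta}$. Off the event, they hold with fixed powers of $N$. Take $K=10$ and recall that $\nu=O(N^{-1/2})$. We obtain
$$\Big|\frac d{ds}\mathbb Ef(H_s)\Big|\le CN^{8\zeta}.$$
Since $t_0N^{8\zeta}\to0$, it follows that $\mathbb EF(H)-\mathbb EF(H_{1-t_0})\to0$.

**From $H_{1-t_0}$ to $V$.** We use the following case of a theorem of Landon, Sosoe and Yau [13, Theorem 2.2 and, for $\beta=2$, the remark following it].

> Let $B$ be a deterministic self-adjoint matrix with $\|B\|\le C$. Suppose its Stieltjes transform satisfies $c\le\operatorname{Im}m_B(E+\mathrm iy)\le C$ for $|E-E_0|\le N^{-1/8}$ and $N^{-3/4}\le y\le10$. Let $m_{fc}(z)$ be the unique solution in the upper half-plane of $w=m_B(z+t_0w)$, and let $\rho_{fc}$ be the associated density. Rescale the correlation functions of $B+\sqrt{t_0}V$ at $E_0$ by $N\rho_{fc}(E_0)$, and those of $V$ by $N\rho_{sc}(E_0)$. Then their difference tends to zero against every smooth compactly supported test function.

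Condition on $H$ lying in the event of Corollary 2, and take $B=\sqrt{1-t_0}\,H$. Integration by parts gives $m_B(z)=m_{sc}(z)+o(1)$, uniformly for $\operatorname{Re}z$ near $E_0$ and $\operatorname{Im}z\ge N^{-3/4}$. So the hypotheses hold.

For $z=E_0+\mathrm iy$ with $0<y\le t_0$, the map $w\mapsto m_B(z+t_0w)$ sends a closed disc of radius $o(1)$ about $m_{sc}(E_0+\mathrm i0)$ into itself. Its fixed point $m_{fc}(z)$ therefore lies in that disc. Hence $\rho_{fc}(E_0)\to\rho_{sc}(E_0)$, and the two rescalings agree asymptotically.

The expectation of $F$ is a finite sum of integrals of correlation functions against smooth compactly supported functions. The exceptional event contributes $o(1)$, since $|F|\le CN^m$. Thus $\mathbb EF(H_{1-t_0})-\mathbb EF(V)\to0$. ∎

## 7. Proof of Theorem 5

We show that a typical state has a witness of bounded operator norm certifying that it is not PPT. This forces a typical sample to lie far from every PPT sample.

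Let $Y=X/\sqrt p$, so that $W=YY^*$. We use Gaussian concentration in two standard forms, with distances measured in $\|\cdot\|_2$.

- A real $L$-Lipschitz function of $Y$ deviates from its mean by more than $u$ with probability at most $2e^{-pu^2/(2L^2)}$.
- If $\mathbb P(Y\in\mathcal A)\ge\frac12$, then $\mathbb P(\operatorname{dist}(Y,\mathcal A)\ge u)\le e^{-pu^2/2}$.

Let $\psi(x)=\min(1,\max(0,-x))$, and define
$$B(Y)=\Big(\psi\big((YY^*)^\Gamma\big)\Big)^\Gamma .$$
Since $\psi\ge0$ and $\operatorname{Tr}(S^\Gamma T)=\operatorname{Tr}(ST^\Gamma)$,
$$\operatorname{Tr}\big(B(Y)Y'Y'^*\big)\ge0\qquad\text{whenever }(Y'Y'^*)^\Gamma\ge0.\tag{12}$$
For $\alpha<4$, the limiting spectral law of $W^\Gamma$ gives positive mass to $(-\infty,0)$. Also $x\psi(x)\le0$ for all $x$. So there is $c_0>0$ such that, with probability tending to one,
$$\operatorname{Tr}\big(B(Y)YY^*\big)=\operatorname{Tr}\big(\psi(W^\Gamma)W^\Gamma\big)\le-c_0N.\tag{13}$$

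**The witness is bounded.** Choose $C_0$ such that $\mathbb P(\|Y\|\le C_0)\to1$. Let $\pi$ be the Hilbert–Schmidt nearest-point projection onto the convex set $\{\|Y\|\le C_0\}$, and put $\widetilde B=B\circ\pi$. The maps $\pi$, $\Gamma$ and $S\mapsto\psi(S)$ are $1$-Lipschitz for $\|\cdot\|_2$, the last one on self-adjoint matrices. Hence $\widetilde B$ is $2C_0$-Lipschitz.

Let $O=O_1\otimes O_2$, with $O_1,O_2$ unitary (orthogonal if $\beta=1$). Then $\widetilde B(OY)=O\widetilde B(Y)O^*$, and $OY$ has the law of $Y$. So $\mathbb E\widetilde B$ commutes with all such $O$, and therefore equals $bI$ for a scalar $b$. Taking traces gives $0\le b\le1$.

For each unit vector $x$, the function $\langle x,\widetilde B(Y)x\rangle$ is $2C_0$-Lipschitz and has mean $b$. A union bound over a $\frac14$-net of the sphere gives
$$\mathbb P\big(\|\widetilde B(Y)-bI\|>2u\big)\le2\cdot9^{2N}e^{-pu^2/(8C_0^2)}.$$
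This tends to zero for a large constant $u$. Hence $\mathbb P(\|B(Y)\|\le C_1)\to1$ for some $C_1=C_1(\alpha)$.

**Separation.** Let $\mathcal A$ be the set of $Y$ satisfying (13), $\|Y\|\le C_0$ and $\|B(Y)\|\le C_1$. For large $d$ it has probability at least $\frac12$. Let $Y\in\mathcal A$ and $(Y'Y'^*)^\Gamma\ge0$, and put $r=\|Y'-Y\|_2$. By (12) and (13),
$$c_0N\le\operatorname{Tr}\big(B(Y)(Y'Y'^*-YY^*)\big)\le C_1\big(2C_0\sqrt N\,r+r^2\big).$$
So $r\ge c_1\sqrt N$ for some $c_1=c_1(\alpha)>0$. Gaussian concentration now gives
$$\mathbb P(W^\Gamma\ge0)\le e^{-c_1^2Np/2}\le e^{-cd^4}.$$

Finally, let $\alpha=1$ and fix $d\ge2$. The non-PPT samples form a nonempty open set, so $\mathbb P(W^\Gamma\ge0)<1$. Decreasing $c$ covers the finitely many remaining values of $d$. ∎
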